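\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{cor}[theorem]{Corollary}

\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\title[Finite group actions, Ricci curvature and $\pi_1$]{Finite group actions, positive Ricci curvature and fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the isotropy of a finite isometric group action can be removed at the cost of four dimensions, without losing a strict lower Ricci curvature bound. As a consequence, Bochner's inequality $b_1\leq n$ fails for $\Z_2$-coefficients: for every $n\geq 11$ there is a closed $n$-manifold of positive Ricci curvature with fundamental group $\Z_2^{2n-10}$.
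\end{abstract}

\maketitle

\section{Introduction}

A basic problem in Riemannian geometry is to determine how large the fundamental group of a closed $n$-manifold $M$ with a lower curvature bound can be.

Bochner \cite{Boc} proved that non-negative Ricci curvature implies $b_1(M;\R)\leq n$.
Gromov and Gallot extended this to almost non-negative Ricci curvature (see \cite[Chapter 5]{Gro99}).
For almost non-negative sectional curvature, Gromov bounded both the number of generators of $\pi_1(M)$ \cite{Gro78} and the Betti numbers over every field \cite{Gro81} in terms of $n$.
Conjecturally the torus has the largest Betti numbers among these manifolds.

For positive Ricci curvature the higher Betti numbers are unbounded, by examples of Sha and Yang \cite{SY}.
The fundamental group, however, remains under control.
Generalizing work of Fukaya--Yamaguchi \cite{FY} and Kapovitch--Petrunin--Tuschmann \cite{KPT}, Kapovitch and Wilking \cite[Corollary 2]{KW} proved that for almost non-negative Ricci curvature $\pi_1(M)$ has a nilpotent subgroup of index at most $C(n)$ which is generated by $n$ elements.
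In particular, $b_1(M;\Z_p)\leq n$ for all primes $p>C(n)$.
This leaves the following question.

\begin{question}\label{q:main}
Let $M$ be a closed $n$-manifold of non-negative Ricci curvature.
Is $b_1(M;K)\leq n$ for every field $K$? Is $\pi_1(M)$ generated by $n$ elements?
\end{question}

Our first result answers both parts in the negative, by a factor which tends to two.

\begin{theorem}\label{thm:betti}
For every $n\geq 7$ there is a closed $n$-manifold $M$ of positive Ricci curvature with
\[\pi_1(M)\cong \Z_2^{\,2n-10}.\]
In particular, $b_1(M;\Z_2)>n$ if $n\geq 11$.
\end{theorem}

To our knowledge, no closed $n$-manifold of non-negative Ricci curvature whose fundamental group needs more than $n$ generators was known before.

For orbifolds such examples are easy to find, since $\Z_2^{2N}$ acts effectively on a flat $N$-torus.
The difficulty lies in making an action free.
The usual method is to pass to the frame bundle, which adds $N(N-1)/2$ dimensions.
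Our main theorem says that four dimensions always suffice.

If a finite group $G$ acts effectively on a connected manifold $X$, we write $\pi_1^{\mathrm{orb}}(X/G)=\pi_1(EG\times_G X)$.
This is the group of all lifts of elements of $G$ to the universal covering of $X$.
It equals $G$ if $X$ is simply connected.

\begin{theorem}\label{thm:main}
Let $X$ be a closed connected Riemannian $N$-manifold with $\Ric>\kappa$, where $\kappa\in\R$.
Let $G$ be a finite group of isometries of $X$ and let $\varepsilon>0$.
Then there is a closed Riemannian manifold $M$ of dimension $N+4$ with
\begin{align*}
\Ric&>\kappa, & \pi_1(M)&\cong\pi_1^{\mathrm{orb}}(X/G), & \diam M&<\diam(X/G)+\varepsilon .
\end{align*}
If the fixed point sets of all non-trivial elements of $G$ have codimension at least three, then there is such a manifold of dimension $N+2$.
\end{theorem}

So, up to a shift of the dimension by four, the fundamental groups of closed manifolds of positive Ricci curvature are the same as the finite isometry groups of the simply connected ones.
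A shift by at least two is necessary: the group $A_5$ acts on the round two-sphere, but it is not the fundamental group of a closed manifold of dimension at most three.

For round spheres and flat tori the theorem has the following consequences.

\begin{cor}\label{cor:linear}
For $n\geq 6$, every finite subgroup of $O(n-3)$ is the fundamental group of a closed $n$-manifold of positive Ricci curvature.
The index in the theorem of Kapovitch and Wilking therefore grows faster than exponentially:
\[C(n)\geq (n-2)!/2^{n-3}.\]
\end{cor}

\begin{cor}\label{cor:cryst}
Let $\varepsilon>0$.
Every $N$-dimensional crystallographic group is the fundamental group of a closed $(N+4)$-manifold with $\Ric\cdot\diam^2>-\varepsilon$.
There is also a closed $8$-manifold with $\Ric\cdot\diam^2>-\varepsilon$ whose first $\Z_2$-Betti number is $9$.
\end{cor}

These results add to recent evidence that Ricci curvature restricts the fundamental group less than was expected.
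Fukaya and Yamaguchi \cite{FY} conjectured that non-negative sectional curvature forces $\pi_1(M)$ to have an abelian subgroup of index bounded in terms of $n$.
Bru\`e, Naber and Semola \cite{BNS} disproved the analogue for Ricci curvature.
They start from non-free actions on four-manifolds and use a version of the frame bundle to obtain free actions in dimension nine.
Wiemeler \cite{Wie} proved the conjecture in the presence of certain continuous torus actions and showed that the examples of \cite{BNS} with large fundamental group do not admit almost non-negative sectional curvature.
Our construction is specific to Ricci curvature.
It settles neither the Fukaya--Yamaguchi conjecture nor the Betti number conjecture for sectional curvature, and it leaves Question~\ref{q:main} open in odd characteristic.

The proof of Theorem~\ref{thm:main} rests on a drilling lemma for weighted manifolds with convex boundary.
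It removes an arbitrary submanifold of codimension at least three and preserves both the convexity of the boundary and a strict lower bound on the Bakry--\'Emery tensor $\Ric_2$.
Since it does not change the dimension, it can be repeated as often as there are singular strata.
Only at the very end is the weight converted into a small two-sphere.
A second two-sphere takes care of the strata of codimension one and two.

The closest earlier constructions are the surgeries of Sha--Yang \cite{SY} and Anderson \cite{And90,And92}, and from the latter we take the Schwarzschild metric as a local model.
The relation between weights and small sphere fibers is described by Lott \cite{Lot}.
Hupp, Naber and Wang \cite{HNW} used a warped two-sphere to change the topology of a base at small scales, and Reiser and Tripaldi \cite{RT} studied surgery for positive Bakry--\'Emery curvature under local symmetry assumptions.
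The conformal change in Lemma~\ref{lem:conformal} is familiar from the theory of static metrics in general relativity.

We prove the drilling lemma in Section~\ref{sec:technical}.
Section~\ref{sec:spheres} contains the two constructions with two-spheres, and Section~\ref{sec:proof} the proof of Theorem~\ref{thm:main}.
In Section~\ref{sec:examples} we deduce Theorem~\ref{thm:betti} and the corollaries.

\section{The main technical lemma}\label{sec:technical}

We regard symmetric two-tensors as quadratic forms.
For a metric $g$, a function $\psi$ and $q>0$ put
\[\Ric_q(g,\psi)=\Ric_g+\nabla^2\psi-\tfrac1q\,d\psi^2=\Ric_g-q\,\frac{\nabla^2 f}{f},\qquad f=e^{-\psi/q},\]
and $\Delta_\psi u=\Delta u-\langle d\psi,du\rangle$.
Throughout, $\chi:[0,\infty)\to[0,1]$ is a smooth non-increasing function with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

Fix a finite group $G$ and $\kappa\in\R$.
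Let $X$ be a compact connected manifold, possibly with boundary, with an effective smooth $G$-action.
An \emph{admissible structure} on $X$ consists of an invariant metric $g$ and an invariant smooth function $\psi$ such that $\Ric_2(g,\psi)>\kappa g$ and $\partial X$ is strictly convex.
No boundary condition is imposed on $\psi$.
We write $D(X)$ for the diameter of $X/G$.

In a collar of $\partial X$ we have $g=dt^2+g_t$, where $t$ is the distance to the boundary.
Strict convexity means that $\partial_tg_t<0$ at $t=0$.
We call a compact submanifold $Z\subset X$ with $\partial Z=Z\cap\partial X$ \emph{straight} if it has the form $\partial Z\times[0,t_0)$ in some such collar.
Here $\partial Z$ may be empty.

\begin{lemma}\label{lem:drill}
Let $X$ have an admissible structure, let $Z\subset X$ be an invariant straight submanifold of codimension $c\geq3$, and let $\varepsilon>0$.
Then there is an invariant compact smooth domain $X'\subset X\setminus Z$ which is a deformation retract of $X\setminus Z$ and has an admissible structure with $D(X')<D(X)+\varepsilon$.
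\end{lemma}

By general position, $X'$ is connected and $\pi_1(X')\to\pi_1(X)$ is an isomorphism.
We prepare the proof with two lemmas.

\begin{lemma}\label{lem:conformal}
On a manifold of dimension $N\geq 2$ let $g'=e^{2\varphi}g$ and $\psi'=\psi+(N-2)\varphi$. Then
\begin{equation}\label{eq:conf}
\Ric_2(g',\psi')=\Ric_2(g,\psi)-(\Delta_\psi\varphi)\,g-N\,d\varphi\,d\psi-\tfrac{N(N-2)}{2}\,d\varphi^2 .
\end{equation}
If $\varphi=N^{-2}\log U$ for a positive function $U$, then
\begin{align}
\Ric_2(g',\psi')&\geq\Ric_1(g,\psi)-\frac{\Delta_\psi U}{N^2U}\,g,\label{eq:conf1}\\
\Ric_2(g',\psi')&\geq\Ric_2(g,\psi)-\frac{\Delta U+(N+1)|d\psi||dU|}{N^2U}\,g.\label{eq:conf2}
\end{align}
\end{lemma}
\begin{proof}
The formulas for a conformal change are
\begin{align*}
\Ric_{g'}&=\Ric_g-(N-2)(\nabla^2\varphi-d\varphi^2)-\bigl(\Delta\varphi+(N-2)|d\varphi|^2\bigr)g,\\
\nabla^2_{g'}\psi'&=\nabla^2\psi'-2\,d\varphi\,d\psi'+\langle d\varphi,d\psi'\rangle g.
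\end{align*}
Add them and subtract $\frac12(d\psi')^2$. The Hessian of $\varphi$ cancels, and we obtain \eqref{eq:conf}.

For $\varphi=N^{-2}\log U$ we have $-\Delta_\psi\varphi=-\Delta_\psi U/(N^2U)+N^2|d\varphi|^2$.
Now \eqref{eq:conf2} follows from the Cauchy--Schwarz inequality.
For \eqref{eq:conf1} use $\Ric_2=\Ric_1+\frac12d\psi^2$ and $\frac12d\psi^2-N\,d\varphi\,d\psi\geq-\frac{N^2}{2}d\varphi^2$.
\end{proof}

Next we treat a linear subspace of Euclidean space.
Let $g_0$ be the standard metric on $\R^N=\R^c\times\R^{N-c}$, where $c\geq 3$, and let $r$ be the norm of the first component.

\begin{lemma}\label{lem:model}
There are $1<r_0<r_1$ and smooth functions $a>0$, $b\geq0$ and $w$ on $[r_0,\infty)$ with the following properties.
\begin{enumerate}
\item On $\{r\geq r_0\}$ we have $\Ric_2\bigl(a(r)g_0+b(r)dr^2,\,w(r)\bigr)>0$.
\item The boundary $\{r=r_0\}$ is strictly convex for this metric.
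\item For $r\geq r_1$ we have $a=e^{2\varphi}$, $b=0$ and $w=(N-2)\varphi$, where $\varphi=N^{-2}\log(1+r^{-1/2})$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a large constant $K$ and $r>1$ put
\[V=1-\chi(r/K)\,r^{2-c},\qquad g_1=g_0+(V^{-1}-1)\,dr^2,\qquad\psi_1=-\tfrac12\log V.\]
The eigenvalues of $\Ric_1(g_1,\psi_1)$ on the radial direction, on the spheres $S^{c-1}$ and on $\R^{N-c}$ are
\[-\frac{V''}{2}-\frac{(c-1)V'}{2r},\qquad\frac{(c-2)(1-V)}{r^2}-\frac{V'}{r},\qquad 0.\]
They vanish for $r\leq K$, where this is the Schwarzschild solution, and for $r\geq2K$.
On $[K,2K]$ they are $O(K^{-3})$.

Define
\[U(r)=1+\int_r^\infty\frac{x^{-3/2}}{2V(x)}\,dx .\]
Then $U=1+r^{-1/2}$ for $r\geq 2K$, and
\[\Delta_{\psi_1}U=r^{1-c}\bigl(r^{c-1}VU'\bigr)'=-\tfrac{2c-5}{4}\,r^{-5/2}\leq-\tfrac14\,r^{-5/2},\]
where the Laplacian is that of $g_1$.
Set $\varphi=N^{-2}\log U$ and
\[a=e^{2\varphi},\qquad b=e^{2\varphi}(V^{-1}-1),\qquad w=\psi_1+(N-2)\varphi .\]
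By \eqref{eq:conf1}, the tensor in (1) is at least
\[\Ric_1(g_1,\psi_1)+\frac{r^{-5/2}}{4N^2U}\,g_1 .\]
For large $K$ we have $U\leq2$ on $[K,2K]$, and the second term dominates the error $O(K^{-3})$ there.
Hence (1) holds on all of $\{r>1\}$, and (3) holds with $r_1=2K$.

The new metric is $e^{2\varphi}\bigl(V^{-1}dr^2+r^2g_{S^{c-1}}+g_{\R^{N-c}}\bigr)$.
So (2) holds if $e^{\varphi}$ and $re^{\varphi}$ have negative derivative at $r_0$, that is, if $\varphi'(r_0)<-1/r_0$.
As $r\to1$, the function $-U'$ is comparable to $(r-1)^{-1}$ and $U$ is comparable to $|\log(r-1)|$.
Thus $\varphi'\to-\infty$, and every $r_0$ close to $1$ will do.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:drill}]
Let $N=\dim X$.
We insert a very small copy of the model along $Z$.

\emph{Step 1: the radial function.}
Choose $0<\eta<1/2$ such that every constant metric $h$ on $\R^N$ with $|h-g_0|\leq\eta$ satisfies:
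\begin{enumerate}
\item[(a)] $\Ric_2(ah+b\,dr^2,w)>0$ on $\{r_0\leq r\leq r_1\}$, and $\{r=r_0\}$ is strictly convex for $ah+b\,dr^2$;
\item[(b)] $\Delta_h r^{-1/2}<-\frac18\,r^{-5/2}$.
\end{enumerate}
This is possible because both statements hold for $h=g_0$.
Indeed, by invariance under translations along $\R^{N-c}$, and by homogeneity in (b), they need only be checked on compact sets.

Let $\hat g$ be an invariant metric on $X$ with $|g-\hat g|_{\hat g}\leq\eta$ which equals the product metric $dt^2+g|_{\partial X}$ near $\partial X$.
It is obtained by interpolation in a thin collar.
Let $\rho$ be the $\hat g$-distance to $Z$.
On a thin tube about $Z$, the function $\rho$ is smooth away from $Z$.
Since $Z$ is straight, $\rho$ is independent of $t$ on the part of this tube near $\partial X$.

We will use the following blow-up, for which we extend all data slightly across $\partial X$.
Let $z_j\in Z$ and $s_j\to0$.
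Take $\hat g$-Fermi coordinates along $Z$ centered at $z_j$ and dilate them by $s_j^{-1}$.
In these coordinates $\rho/s_j=r$.
After passing to a subsequence, $s_j^{-2}g$ converges smoothly on compact sets to a constant metric $h$ with $|h-g_0|\leq\eta$, and $\psi-\psi(z_j)$ converges to zero.

Together with (b) this gives $\Delta_g\rho^{-1/2}\leq-\frac18\rho^{-5/2}$ for small $\rho$.
Hence there is $\rho_1>0$, with $\{\rho\leq3\rho_1\}$ inside the tube, such that
\begin{equation}\label{eq:super}
-\Delta_g\rho^{-1/2}\geq(N+1)|d\psi||d\rho^{-1/2}|+2N^2|\kappa|\rho^{-1/2}\qquad\text{for }0<\rho\leq\rho_1 .
\end{equation}

\emph{Step 2: the new structure.}
For $0<\delta<\rho_1/r_1$ we define an invariant pair $(g_\delta,\psi_\delta)$ on $\{\rho\geq\delta r_0\}$.
For $\rho\leq\rho_1$ let
\[g_\delta=a(\rho/\delta)\,g+b(\rho/\delta)\,d\rho^2,\qquad\psi_\delta=\psi+w(\rho/\delta).\]
For $\rho\geq\delta r_1$ let $g_\delta=e^{2\varphi}g$ and $\psi_\delta=\psi+(N-2)\varphi$, where
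\[\varphi=N^{-2}\log U,\qquad U=1+\chi(\rho/\rho_1)\,(\delta/\rho)^{1/2}.\]
By Lemma~\ref{lem:model}(3) the definitions agree on the overlap.
We claim that $\Ric_2(g_\delta,\psi_\delta)>\kappa g_\delta$ for small $\delta$.

On $\{\rho\geq\rho_1\}$ this holds because $(g_\delta,\psi_\delta)$ converges smoothly to $(g,\psi)$.

On $\{\delta r_1\leq\rho\leq\rho_1\}$ we have $1\leq e^{2\varphi}\leq U\leq2$.
So \eqref{eq:conf2} and \eqref{eq:super} give
\[\Ric_2(g_\delta,\psi_\delta)>\bigl(\kappa+|\kappa|(U-1)\bigr)g\geq\kappa e^{2\varphi}g.\]

On $\{\delta r_0\leq\rho\leq\delta r_1\}$ apply the blow-up with $s_j=\delta_j\to 0$ and arbitrary centers.
Then $\delta_j^{-2}g_{\delta_j}$ subconverges to $ah+b\,dr^2$.
The two-tensor $\Ric_2$ is unchanged when the metric is scaled, so it converges to a positive definite tensor by (a), while $\kappa g_{\delta_j}$ converges to zero.
This proves the claim.
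The same argument shows that the face $\{\rho=\delta r_0\}$ is strictly convex for small $\delta$.

\emph{Step 3: the boundary.}
Near $\partial X$ the metric $g_\delta$ has the form
\[A\,dt^2+(A\,g_t+B\,d\rho^2),\]
where $A>0$, $B$ and $d\rho$ are independent of $t$.
Since $A\,\partial_tg_t<0$ at $t=0$, the remaining part of $\partial X$ is still strictly convex.

The two faces meet transversally, and we round the corner between them.
For large $L$ the invariant defining functions
\[F_1=e^{-Lt}-1,\qquad F_2=e^{-L(\rho-\delta r_0)}-1\]
have positive definite $g_\delta$-Hessians near the corner, because their zero sets are strictly convex.
Let $\omega$ be a smooth even convex function which equals $|x|$ outside a very short interval about zero.
Near the corner replace $\{F_1,F_2\leq0\}$ by
\[\{F_1+F_2+\omega(F_1-F_2)\leq0\}.\]
Since $|\omega'|\leq1$, the new defining function has non-zero differential and positive definite Hessian.
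The resulting domain $X'$ is invariant and strictly convex, and $X\setminus Z$ retracts onto it along the radial segments of the tube.

\emph{Step 4: the diameter.}
We have $g_\delta\leq C\hat g$ with $C$ independent of $\delta$.
So there is $s>0$ such that, for all small $\delta$, every point of $X'$ is joined to $\{\rho\geq s\}$ by a radial segment of $g_\delta$-length less than $\varepsilon/4$.
By general position and compactness there is $s'>0$ such that any two $G$-orbits in $\{\rho\geq s\}$ are joined within $\{\rho\geq s'\}$ by a path of $g$-length less than $D(X)+\varepsilon/3$.
On the latter set $g_\delta$ converges uniformly to $g$.
Hence $D(X')<D(X)+\varepsilon$ for small $\delta$.
\end{proof}

\section{Two-sphere fibers}\label{sec:spheres}

We use two-spheres in two ways.
The first is a weighted version of the standard construction of positive Ricci curvature on bundles \cite{Nas}.

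\begin{lemma}\label{lem:bundle}
Let $X$ have an admissible structure, let $E\to X$ be a Euclidean $G$-vector bundle of rank three, and let $\varepsilon>0$.
Then the unit sphere bundle $S(E)$ has an admissible structure with $D(S(E))<D(X)+\varepsilon$.
\end{lemma}
\begin{proof}
Choose an invariant metric connection on $E$.
Let $g^\alpha$ be the connection metric on $S(E)$ with totally geodesic fibers of radius $\alpha$.
We pull back functions from $X$ without changing notation, and measure all errors with $g^\alpha$.
The O'Neill tensor is $O(\alpha)$.
With respect to the splitting into horizontal and vertical spaces, the formulas for the canonical variation \cite[9.70]{Bes} give
\[\Ric_{g^\alpha}=\Ric_g\oplus\,\alpha^{-2}g^\alpha|_{\mathrm{vert}}+O(\alpha).\]
Similarly $\nabla^2_{g^\alpha}u=\nabla^2_gu\oplus0+O(\alpha)$ for each function $u$ on $X$.
Thus $\Ric_2(g^\alpha,\psi)\geq\kappa'g^\alpha$ for some $\kappa'>\kappa$ and all small $\alpha$.
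Taking $u=t$, we see that the principal curvatures of the boundary are bounded below by $-O(\alpha)$.

Let $\varphi$ be an invariant function on $X$ with positive outward normal derivative along $\partial X$, and apply the change in Lemma~\ref{lem:conformal} to $(g^\alpha,\psi)$.
If $\varphi$ is sufficiently $C^2$-small, then by \eqref{eq:conf} the bound $\Ric_2>\kappa$ holds for all small $\alpha$.
The boundary becomes strictly convex once $\alpha$ is small compared with the normal derivative of $\varphi$.
The diameter bound holds when $\varphi$ and $\alpha$ are small.
\end{proof}

The second construction removes the weight and the boundary at the same time.

\begin{lemma}\label{lem:cap}
Let $X$ have an admissible structure and let $\varepsilon>0$.
Then the closed manifold
\[Y=\partial(X\times D^3)=(X\times S^2)\cup(\partial X\times D^3),\]
with $G$ acting on the first factors, has an invariant metric with $\Ric>\kappa$ and $\diam(Y/G)<D(X)+\varepsilon$.
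The projection $Y\to X$ induces an isomorphism of fundamental groups.
\end{lemma}
\begin{proof}
The complement in $Y$ of the codimension-three submanifold $\partial X\times\{0\}$ retracts onto $X\times S^2$.
This proves the last claim.

Let $\zeta$ be a smooth concave function with $\zeta(x)=x$ for $x\leq\frac12$ and $\zeta(x)=1$ for $x\geq2$, and put $m(x,y)=y\,\zeta(x/y)$.
Then $m$ is concave, homogeneous of degree one and non-decreasing in both variables.
It equals $\min(x,y)$ unless $\frac12<x/y<2$.
Writing $m_1,m_2\geq 0$ for its partial derivatives, we have for positive functions $u,v$
\begin{equation}\label{eq:min}
m(u,v)=m_1u+m_2v,\qquad\nabla^2m(u,v)\leq m_1\nabla^2u+m_2\nabla^2v.
\end{equation}

\emph{Step 1: a warping function which vanishes on the boundary.}
Put $Q(u)=u(\Ric_g-\kappa g)-2\nabla^2u$.
By assumption $Q(f)>0$ for $f=e^{-\psi/2}$.
Let $\theta(t)=t-t^2$.
By strict convexity,
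\[\nabla^2\theta=(1-2t)\nabla^2t-2\,dt^2\]
is negative definite along $\partial X$.
Hence $Q(\theta)>0$ on a collar $\{t\leq t_1\}$.
Choose $\Lambda$ with $\Lambda\theta(t_1)>2\max f$.
Let $F=m(f,\Lambda\theta)$ on this collar and $F=f$ elsewhere.
Then $F$ is smooth and invariant, $F=\Lambda\theta$ near $\partial X$, and $Q(F)>0$ by \eqref{eq:min}.

Over the interior of $X$ consider the warped product $g+\lambda^2F^2g_{S^2}$.
Its Ricci tensor has no mixed terms.
On $TX$ it equals $\Ric_g-2\nabla^2F/F>\kappa g$, and on unit vectors tangent to $S^2$ it equals
\[F^{-2}\bigl(\lambda^{-2}-|dF|^2-F\Delta F\bigr).\]
This exceeds $\kappa$ for small $\lambda$.
If $\partial X=\emptyset$ we are done.
Otherwise fix a small $\lambda$ with $\alpha:=\lambda\Lambda\leq\frac18$.
Near $t=0$ the metric is
\begin{equation}\label{eq:cone}
dt^2+g_t+\alpha^2\theta(t)^2g_{S^2}.
\end{equation}

\emph{Step 2: smoothing.}
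Let $A=\frac12g_t^{-1}\partial_tg_t$.
There is $\mu>0$ with $A\leq-\mu$ on a fixed collar.
Consider a metric
\begin{equation}\label{eq:cap}
du^2+g_{\sigma(u)}+h(u)^2g_{S^2},
\end{equation}
where $\sigma$ takes values in this collar, $0\leq\sigma'\leq1$, $\sigma''\geq0$, $0\leq h'\leq1$ and $h''\leq 0$.
The level sets of $u$ have shape operator $S=\sigma'A\oplus(h'/h)\,\mathrm{Id}$.
The Ricci curvature is $-\tr S'-\tr S^2$ on $\partial_u$.
On the level sets it is the intrinsic Ricci curvature minus $S'+(\tr S)S$, and the mixed term is $\operatorname{div}S-d\tr S$.
Therefore, up to a tensor whose norm is bounded by a constant $B$ depending only on $g$, the Ricci tensor of \eqref{eq:cap} is block diagonal with blocks
\begin{align*}
&-\sigma''\tr A-2h''/h&&\text{on }\partial_u,\\
&-(\sigma''+2\sigma'h'/h)A&&\text{on }T\partial X,\\
&(1-h'^2)/h^2-h''/h-\sigma'(h'/h)\tr A&&\text{on }TS^2.
\end{align*}
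Put $L=B+|\kappa|+1$.
We obtain $\Ric\geq|\kappa|+1$ as soon as
\begin{equation}\label{eq:need}
h''\leq-Lh\qquad\text{and}\qquad2\mu\,\sigma'h'/h\geq L.
\end{equation}

For small $\tau>0$ and $0\leq u\leq\tau$ define
\[h(u)=m\bigl(L^{-1/2}\sin(L^{1/2}u),\ \alpha\,\theta(u+\tau/2)\bigr).\]
Near $u=0$ this is the first argument.
For $u\geq\tau/2$ it is the second, since there the first is at least $u/2$ and the second is at most $u/4$.
Both arguments satisfy $y''\leq-Ly$, and by \eqref{eq:min} so does $h$.
By concavity, $h\leq u$ and $1\geq h'\geq h'(\tau)\geq\alpha/2$.

Choose a smooth odd non-decreasing function $\beta$ with $\beta=1$ on $[\frac12,\infty)$ and $\beta(x)\geq x$ on $[0,1]$.
Define $\sigma$ by $\sigma'(u)=\beta(u/\tau)$ and $\sigma(\tau/2)=\tau$.
Then $\tau/2\leq\sigma\leq 3\tau/2$ and $\sigma'h'/h\geq\alpha/(2\tau)$.
So \eqref{eq:need} holds for small $\tau$.

Since $\sigma$ is even and $h=L^{-1/2}\sin(L^{1/2}u)$ near zero, \eqref{eq:cap} is a smooth invariant metric on $\partial X\times D^3$.
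For $u\geq\tau/2$ it agrees with \eqref{eq:cone} under the substitution $t=u+\tau/2$.
We use it to replace the part $\{t<\tau\}$ of the warped product.
This gives the required metric on $Y$.
The diameter bound holds if first $\lambda$ and then $\tau$ are chosen small enough.
\end{proof}

\section{Removing isotropy}\label{sec:proof}

We now prove Theorem~\ref{thm:main}.
For a point $x$ of a $G$-manifold $X$ let $c(x)$ be the codimension of the subspace of $T_xX$ fixed by the isotropy group $G_x$.
If $X$ is connected and the action is effective, then $G_x$ acts faithfully on $T_xX$.
In particular $c(x)=0$ if and only if $G_x$ is trivial.

\begin{lemma}\label{lem:strata}
Let $X$ have an admissible structure.
The set on which $c$ is maximal is an invariant straight submanifold of codimension $\max c$.
Consequently, finitely many applications of Lemma~\ref{lem:drill} lead to a domain on which $c\leq2$.
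\end{lemma}
\begin{proof}
In a chart about $x$ in which $G_x$ acts linearly, every nearby point $y$ has $G_y\subset G_x$.
Hence $c(y)\leq c(x)$.
Equality holds if and only if the two groups have the same fixed subspace, that is, if and only if $G_x$ fixes $y$.
So the set in question is a compact submanifold of the stated codimension.
It is straight because $G$ acts on the collar $\partial X\times[0,t_0)$ through the first factor.
If $\max c\geq3$, removing it by Lemma~\ref{lem:drill} lowers $\max c$.
\end{proof}

Strata of codimension one and two cannot be drilled out in this way.
Instead we raise their codimension by means of a vector bundle of rank three.

\begin{lemma}\label{lem:rank3}
Let $X$ be an $N$-manifold with an admissible structure and $c\leq2$.
Assume that $\Sigma=\{c=2\}$ is empty or has a $G$-invariant orientation.
Then there is a Euclidean $G$-vector bundle $E\to X$ of rank three such that the fixed point set in $S(E)$ of every non-trivial element of $G$ has codimension at least three.
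\end{lemma}
\begin{proof}
Let $\mathfrak{o}=\Lambda^NTX$ and let $\nu$ be the normal bundle of $\Sigma$.
Identify an invariant open tubular neighborhood $T$ of $\Sigma$ equivariantly with $\nu$, and let $\pi:T\to\Sigma$ be the projection.
The invariant orientation of $\Sigma$ and parallel transport along the rays in $T$ give an equivariant isometry $\pi^*\Lambda^2\nu\cong\mathfrak{o}|_T$.

We define $E$ to be $\pi^*(\nu\oplus\Lambda^2\nu)$ over $T$ and $\R\oplus\mathfrak{o}\oplus\mathfrak{o}$ over $X\setminus\Sigma$.
Over a point $v\in T\setminus\Sigma$, with $e=v/|v|$, the two are glued by the equivariant isometry
\[(w,\omega)\longmapsto(\langle e,w\rangle,\ e\wedge w,\ \omega).\]

Let $\gamma\neq1$ fix $x\in X$.
If $x\notin\Sigma$, then $\gamma$ acts on $T_xX$ as a reflection, and hence on $E_x$ as $\mathrm{diag}(1,-1,-1)$.
If $x\in\Sigma$, then $\gamma$ acts trivially on $T_x\Sigma$ and by some $R\neq1$ on $\nu_x$.
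It then acts on $E_x$ as $R\oplus\det R$.
In both cases $\gamma$ acts on the two-sphere $S(E_x)$ as a non-trivial rotation, so its fixed points there are isolated.
Its fixed subspace in $T_xX$ has codimension at least one.
The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The given metric and $\psi=0$ form an admissible structure on $X$.
We apply Lemmas~\ref{lem:drill}, \ref{lem:bundle} and~\ref{lem:cap} a number of times which is bounded in terms of $N$.
At each step the new manifold maps equivariantly to the old one by a map which induces an isomorphism on $\pi_1$.
Moreover, the diameter of the orbit space increases by as little as we wish.

By Lemma~\ref{lem:strata} we first obtain a domain $X_1\subset X$ on which $c\leq2$.

Next we arrange that $\Sigma=\{c=2\}\subset X_1$ has an invariant orientation.
This is automatic if $\Sigma$ is empty or of dimension zero.
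Otherwise note that $G_x$ acts trivially on $\Sigma$ near each $x\in\Sigma$.
Thus $\Sigma/G$ is a compact manifold with boundary and $\Sigma\to\Sigma/G$ is a local diffeomorphism.
Choose a section of the determinant line bundle of $\Sigma/G$ which is transverse to zero and, near the boundary, independent of the collar coordinate.
To do so, choose it on the boundary first and then extend.
The preimage $Z\subset\Sigma$ of its zero set is an invariant straight submanifold of $X_1$ of codimension three, or is empty.
Removing $Z$ by Lemma~\ref{lem:drill} gives a domain $X_2$.
The section defines an invariant orientation of $\Sigma\cap X_2$.

Let $E\to X_2$ be the bundle from Lemma~\ref{lem:rank3}.
By Lemma~\ref{lem:bundle}, the $(N+2)$-manifold $X_3=S(E)$ has an admissible structure.
On $X_3$ the function $c$ does not take the values one and two.
Hence Lemma~\ref{lem:strata} gives a domain $X_4\subset X_3$ on which $G$ acts freely.

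Finally let $Y=\partial(X_4\times D^3)$ with the metric from Lemma~\ref{lem:cap}.
The action on $Y$ is free because $Y$ maps equivariantly to $X_4$.
So $M=Y/G$ is a closed $(N+4)$-manifold with the asserted bounds on curvature and diameter.
The composite $Y\to X$ is equivariant and induces an isomorphism on $\pi_1$.
The homotopy sequences of the Borel fibrations therefore give
\[\pi_1(M)\cong\pi_1(EG\times_GY)\cong\pi_1(EG\times_GX)=\pi_1^{\mathrm{orb}}(X/G).\]

If all non-trivial elements have fixed point sets of codimension at least three in $X$, then $G$ already acts freely on $X_1$.
In this case we apply Lemma~\ref{lem:cap} to $X_1$ and obtain a manifold of dimension $N+2$.
\end{proof}

\section{Examples}\label{sec:examples}

We apply Theorem~\ref{thm:main} to manifolds with large torus symmetry, to round spheres and to flat tori.

\subsection{Fundamental groups with many generators}

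The manifolds in the next lemma arise from $S^3\times T^k$ by surgeries of the type used in \cite{SY} and \cite{And90}.
We give the construction in full, because we need strict positivity together with invariance under reflections.

\begin{lemma}\label{lem:torus}
For every $k\geq0$ there is a closed simply connected $(k+3)$-manifold of positive Ricci curvature with an effective isometric action of $\Z_2^4\times O(2)^k$.
\end{lemma}
\begin{proof}
Let $\Z_2^4$ act on the unit sphere $S^3$ by changing signs of coordinates, and choose distinct free orbits $O_1,\dots,O_k$.
Near each point of these orbits write the round metric as $(1-r^2)^{-1}dr^2+r^2g_{S^2}$.
Choose a small $R>0$ such that the balls $\{r\leq5R\}$ are disjoint.
For $0<\delta<R/2$ let $B$ be the complement of the balls $\{r<\delta\}$.
Let $g_B$ be the metric on its interior which is round outside the large balls and is given inside them by
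\[g_B=V^{-1}dr^2+r^2g_{S^2},\qquad V=(1-r^2)\bigl(1-\chi(r/2R)\,\delta/r\bigr).\]
Denote by a dot the derivative $V^{1/2}\,d/dr$ with respect to arc length.
Define $f(r)$ by
\begin{equation}\label{eq:flux}
f(\delta)=0,\qquad r^2\dot f=\tfrac{\delta}{2}\,(1-r^2)^{1/2}\,\chi(r/R).
\end{equation}
Then $f^2=1-\delta/r$ for $r\leq R$, and $f$ is constant for $r\geq2R$.
Let $f_i$ be equal to $f$ on the balls about $O_i$ and to $f(2R)$ on the rest of $B$.

Let $X$ be obtained from $B\times T^k$ by collapsing the $i$-th circle over the boundary spheres which surround $O_i$.
Since $B$ is simply connected and each circle bounds a disc, $X$ is simply connected.
We give $X$ the metric
\begin{equation}\label{eq:multi}
g_B+\ell^2\sum_{i=1}^kf_i^2\,d\tau_i^2,\qquad\ell=2\delta(1-\delta^2)^{-1/2},\quad\tau_i\in\R/2\pi\Z .
\end{equation}
Near $r=\delta$ we have $r=\delta/(1-f^2)$ and
\[V^{-1}dr^2=\frac{4r^4}{\delta^2(1-r^2)}\,df^2 .\]
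The coefficient is a smooth function of $f^2$ with value $\ell^2$ at $f=0$.
So \eqref{eq:multi} is smooth on $X$.
The group $\Z_2^4\times O(2)^k$ acts effectively by isometries.

For any metric of the form \eqref{eq:multi}, the Ricci tensor over the interior of $B$ is block diagonal.
It equals $\Ric_B-\sum_i\nabla^2f_i/f_i$ on $TB$, and it has the eigenvalue $\lambda_i=-\Delta_X\log f_i$ on the $i$-th circle.
For $r\leq R$ the radial and spherical eigenvalues on $TB$ are
\[-2\frac{\ddot r}{r}-\frac{\ddot f}{f}=2f^2+\frac{\delta}{2r},\qquad-\frac{\ddot r}{r}+\frac{1-\dot r^2}{r^2}-\frac{\dot r\dot f}{rf}=1+f^2 .\]
On the rest of $B$ the metric $g_B$ converges smoothly to the round metric as $\delta\to0$, and each $f_i$ converges to one.
So we can fix $\delta$ such that the block on $TB$ has a positive lower bound.

On the balls about $O_i$ we have $\lambda_i=-(r^2\dot f)\dot{\ }/(r^2f)$.
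By \eqref{eq:flux} this equals $\delta/(2r)$ for $r\leq R$ and is positive wherever $\chi(r/R)>0$.
On the remaining compact set $K_i\subset X$ we have $\lambda_i=0$ and $df_i=0$.

It remains to make $\lambda_i$ positive on $K_i$.
Solve $\Delta_Xv_i=-1$ with zero boundary values on the complement in $X$ of the sets $\{r<R/2\}$ belonging to $O_i$.
The solution is invariant by uniqueness.
After cutting it off within $\{R/2<r<R\}$, we get a smooth invariant function $v_i$ on $X$ which vanishes near $\{f_i=0\}$ and satisfies $\Delta_Xv_i=-1$ on $K_i$.
Replacing each $f_i$ in \eqref{eq:multi} by $e^{sv_i}f_i$ gives a smooth family of invariant metrics, for which
\[\lambda_i(s)=\lambda_i-s\Big(\Delta_Xv_i+\sum_j\langle dv_j,d\log f_i\rangle\Big)+O(s^2).\]
On $K_i$ the coefficient of $s$ is one.
By compactness, $\lambda_i(s)$ has a positive lower bound for each small $s>0$.
The block on $TB$ remains positive.
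Hence these metrics have positive Ricci curvature.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:betti}]
Apply Lemma~\ref{lem:torus} with $k=n-7$.
The diagonal matrices form a subgroup $\Z_2^2\subset O(2)$.
Thus $\Z_2^{2k+4}=\Z_2^{2n-10}$ acts effectively and isometrically on a closed simply connected $(n-4)$-manifold of positive Ricci curvature.
Now use Theorem~\ref{thm:main} with $\kappa=0$.
\end{proof}

\subsection{Finite linear groups}

\begin{proof}[Proof of Corollary~\ref{cor:linear}]
The first claim is Theorem~\ref{thm:main} for the round sphere $S^{n-4}$ and $\kappa=0$.
The symmetric group on $n-2$ letters is a subgroup of $O(n-3)$.
A nilpotent group of permutations of $d$ letters has order at most $2^{d-1}$ \cite{Dix}.
This gives the lower bound for $C(n)$.
\end{proof}

\subsection{Crystallographic groups}

\begin{proof}[Proof of Corollary~\ref{cor:cryst}]
Let $\Gamma$ be a crystallographic group with translation lattice $\Lambda\subset\R^N$.
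The finite group $G=\Gamma/\Lambda$ acts effectively on the flat torus $X=\R^N/\Lambda$, and $\pi_1^{\mathrm{orb}}(X/G)=\Gamma$.
Theorem~\ref{thm:main} applies for every $\kappa<0$ and gives a manifold of diameter less than $\diam(X/G)+1$.
This proves the first claim.

For the second, let $G\cong\Z_2^3$ be generated by the three diagonal involutions of $\R^6$ whose negative entries are in the positions
\[\{1,2,3\},\qquad\{1,4,5\},\qquad\{2,4,6\}.\]
Every non-trivial element of $G$ has three or four negative entries.
So its fixed point set in $\R^6/\Z^6$ has codimension at least three.
The last statement of Theorem~\ref{thm:main} now gives an $8$-manifold $M$ with $\Ric\cdot\diam^2>-\varepsilon$ and $\pi_1(M)=\Z^6\rtimes G$.
Since $G$ acts trivially on $\Z^6/2\Z^6$, we have $H_1(M;\Z_2)\cong\Z_2^9$.
\end{proof}

\end{document}
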